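\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[ruled,vlined]{algorithm2e}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\def\cK{\mathcal{K}}
\def\cM{\mathcal{M}}
\def\EE{\mathbb{E}}
\def\PP{\mathbb{P}}
\def\one{\mathbf{1}}
\def\hr{\widehat{\rho}}
\def\eps{\varepsilon}
\def\lar{\leftarrow}

\begin{document}
\title{Counting and sampling knapsack solutions in quasi-linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This article gives quasi-linear algorithms for counting and sampling the
solutions of a knapsack constraint with $n$ items of arbitrary weights.
The number of solutions is estimated within relative error $\eps$ in expected
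time $O(n\eps^{-2}(\ln n)^5)$, and a solution is drawn within total variation
distance $\delta$ of uniform in expected time $O(n(\ln(n/\delta))^6)$. The
exponent of $n$ is optimal. The best previous bound that we know for counting,
due to Feng and Jin, is $\widetilde O(n^{3/2}\eps^{-2})$. Both algorithms are
built on Boltzmann sampling with rejection. When the parameter is tuned so that
the capacity is roughly a median of the size, $O(n)$ trials are enough for
every instance. These trials are assembled from small pools of random pieces,
at a polylogarithmic cost each, and we prove that they are almost as useful as
independent ones. A bijection extends the results to multisets.
\end{abstract}

\maketitle

\section*{Introduction}

Knapsack solutions are the subsets of a collection of $n$ weighted items whose
total weight does not exceed a given capacity. Geometrically, they are the
vertices of the cube $\{0,1\}^n$ that lie in a half-space. Counting them is a
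\#P-complete problem, known as \#Knapsack, which has long been a test case for
methods of approximate counting. Dyer, Frieze, Kannan, Kapoor, Perkovic and
Vazirani~\cite{DFKKPV} found a subexponential approximation algorithm. Morris
and Sinclair~\cite{MS} obtained the first polynomial one, by proving that a
random walk on the solutions mixes rapidly. Dyer~\cite{Dy} then combined
rounding, dynamic programming and rejection to reach relative error $\eps$ in
time $\widetilde O(n^{5/2}+n^2\eps^{-2})$, where $\widetilde O$ hides
logarithmic factors. There are also deterministic algorithms, running in time
$\widetilde O(n^3\eps^{-1})$~\cite{GKMSVV} and
$\widetilde O(n^{5/2}\eps^{-3/2})$~\cite{GMW}. For constant $\eps$, Dyer's
bound stood for twenty years, until Feng and Jin~\cite{FJ} reached
$\widetilde O(n^{3/2}\eps^{-2})$ by refining his method with tools from
fine-grained complexity. Their work leaves open whether the exponent of $n$
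can be lowered to~$1$. We show here that it can.

Our starting point is the strategy that Bodini, Fusy and Pivoteau~\cite{BFP}
designed for plane partitions. They move, by a size-preserving bijection, to a
class whose Boltzmann distribution~\cite{DFLS} is a product of independent
laws. They tune the Boltzmann parameter according to the target size, and they
repeat trials until the target is hit. The complexity is then the cost of a
trial multiplied by the number of trials. Subsets and multisets of items also
have Boltzmann distributions of product form, so the strategy applies to them.
Two obstacles stand in the way of a quasi-linear bound.

The first is the number of trials. In~\cite{BFP} it is obtained from the
asymptotics of an explicit generating function. Here the weights are
arbitrary, and the size need not obey any local limit law. We tune the
parameter on a \emph{median} of the size rather than on its mean. A short
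isoperimetric argument then shows that a trial is accepted with probability at
least $1/(6n)$, whatever the weights.

The second obstacle is that $O(n)$ trials of cost $O(n)$ each still take
quadratic time. We turn this product into a sum by recycling. The items are
split at random into a polylogarithmic number of groups, a pool of Boltzmann
samples is drawn for each group, and a trial takes one sample from each pool.
Since the size is additive, the trial is evaluated without looking at its
items. Such trials are dependent, and bounding their correlation is the main
technical task. For the light items we use hypercontractivity. For the heavy
items hypercontractivity is too weak, but these items are rarely selected, so
that we can afford much larger pools.

We obtain an estimate of the number of solutions in expected time
$O(n\eps^{-2}(\ln n)^5)$, and an almost uniform sampler of expected time
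$O(n(\ln(n/\delta))^6)$, where $\delta$ bounds the error in total variation.
To our knowledge, no quasi-linear algorithm was known for either task. The
algorithms are randomised, and we do not improve on the deterministic ones when
$\eps$ is smaller than about $n^{-2}$. We have not tried to optimise the
logarithmic factors or the constants, which are large.

Several ingredients have a history of their own. The Boltzmann change of
measure is the exponential tilting of rare-event simulation~\cite{Si}.
Splitting a Boltzmann sample to accelerate rejection is the idea of the
probabilistic divide-and-conquer of Arratia and DeSalvo~\cite{AD}. Averages
over recombined samples are studied in statistics as product-form
estimators~\cite{KCJ}. Random splitting of the items was used for subset sums by
Bringmann~\cite{Br}, and then in~\cite{FJ}, where tiny weights also receive a
separate treatment. Finally, our sampler removes a bias by an auxiliary
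simulation, in the spirit of~\cite{MGM,ADH}.

\medskip
{\bf Outline of the paper.}
Section~\ref{sec:def} fixes the notation, and Section~\ref{sec:bij} reduces
multisets to subsets. Section~\ref{sec:boltz} describes the Boltzmann model and
the model of computation. The algorithms are given in Section~\ref{sec:algo},
together with the main statements (Theorems~\ref{theo:count}
and~\ref{theo:sample}). These are proved in Section~\ref{sec:comp}.

\section{Definitions}\label{sec:def}

An \emph{instance} consists of positive integer \emph{weights}
$w_1,\ldots,w_n$ and a positive integer \emph{capacity} $T$. The \emph{size} of
a set $S\subseteq[n]:=\{1,\ldots,n\}$ is $w(S):=\sum_{i\in S}w_i$, and the same
notation is used for sums of other quantities indexed by the items. The class
of \emph{solutions} is
\[
\cK:=\{S\subseteq[n]:\ w(S)\le T\}.
\]
We write $K:=|\cK|$, and we denote by $\pi$ the uniform distribution on $\cK$.
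After deleting the items heavier than $T$ and sorting the others, in time
$O(n\ln n)$, we assume that
\[
w_1\le w_2\le\cdots\le w_n\le T\qquad\text{and}\qquad n\ge2 .
\]

Throughout, $\delta\in(0,1/2]$ is an error parameter, and
\begin{equation}\label{eq:A}
A:=\lceil\ln(100n/\delta)\rceil,\qquad r:=4A^2,\qquad \kappa:=C_0A^2,\qquad M:=6n .
\end{equation}
Note that $A\ge6$ and $ne^{-A}\le1/100$. The absolute constant $C_0$ is chosen
so that
\begin{equation}\label{eq:C0}
\sqrt{2/C_0}\le\tfrac12\min\big(\varphi(6),\Phi(-7)\big),
\end{equation}
where $\varphi$ and $\Phi$ are the density and the distribution function of the
standard normal law. All constants below, including those in the $O$ notation,
are absolute.

\section{Euler's bijection}\label{sec:bij}

If each item may be taken any number of times, the relevant class is that of
the multisets of size at most $T$,
\[
\cM:=\Big\{(m_1,\ldots,m_n)\in\mathbb Z_{\ge0}^n:\ \sum_i m_iw_i\le T\Big\}.
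\]
These are the lattice points of a simplex. Euler's identity
$1/(1-x)=\prod_{j\ge0}(1+x^{2^j})$ brings them back to subsets.

\begin{proposition}\label{prop:euler}
Consider the instance of capacity $T$ with one item $(i,j)$ of weight $2^jw_i$
for each $i\in[n]$ and $j\ge0$ such that $2^jw_i\le T$. Its solutions are in
size-preserving bijection with $\cM$, by the rule
$m_i=\sum_{j:(i,j)\in S}2^j$.
\end{proposition}
\begin{proof}
The rule reads the items $(i,j)$ as the binary digits of $m_i$, so it is
injective and preserves the size. In an element of $\cM$ one has
$m_iw_i\le T$, so every non-zero digit of $m_i$ corresponds to an item.
\end{proof}

\section{Boltzmann sampling}\label{sec:boltz}

We write the Boltzmann parameter as $x=e^{-t/T}$ with $t\ge0$, and we set
\[
a_i:=\frac{tw_i}{T},\qquad p_i:=\frac1{1+e^{a_i}},\qquad
Z:=\prod_{i=1}^n(1+e^{-a_i}).
\]

\begin{definition}[Boltzmann model]
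The \emph{Boltzmann model} at $t$ is the distribution
$\mu(S):=x^{w(S)}/Z=e^{-a(S)}/Z$ on all subsets of $[n]$. Under $\mu$ the items
are selected independently, item $i$ with probability $p_i$.
\end{definition}

For $B\subseteq[n]$, we denote by $\Gamma(B)$ a sampler for the trace of $\mu$
on $B$. It need not visit the items that it leaves out. One tabulates the
partial sums of the numbers $-\ln(1-p_i)$ along $B$, in time $O(|B|)$. To pass
from one selected item to the next, one adds a standard exponential variable to
the current partial sum, and finds by binary search the first partial sum that
exceeds the result. A call to $\Gamma(B)$ thus has expected cost
\begin{equation}\label{eq:cost}
O\big((1+p(B))\ln n\big).
\end{equation}

Define the \emph{score} of a set $S$ and the \emph{acceptance probability} by
\[
f(S):=e^{a(S)-t}\,\one_{\cK}(S)\in[0,1],\qquad \rho:=\EE_\mu f .
\]
The product $\mu(S)f(S)$ equals $e^{-t}/Z$ on $\cK$ and vanishes elsewhere.
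Hence
\begin{equation}\label{eq:basic}
K=Ze^t\rho\qquad\text{and}\qquad \mu(S)f(S)=\rho\,\pi(S).
\end{equation}
Counting therefore amounts to estimating $\rho$. Moreover, a Boltzmann sample
that is accepted with probability equal to its score is a uniform solution.

\medskip
\noindent{\bf Complexity model.}
As is customary for Boltzmann samplers~\cite{DFLS,BFP}, we work with real
numbers. Arithmetic operations, comparisons, $\exp$, $\ln$ and uniform random
draws have unit cost. Little precision is needed, however. The only exact
computations are sums of weights and their comparison with $T$. The parameter
$t$ is a dyadic number in $[0,n]$ with $O(\ln n)$ bits. The other quantities
(probabilities, partial sums, scores and $\ln Z$) are only needed to absolute
precision $(\eps\delta/n)^{O(1)}$. Indeed, such errors change the law of each
random draw by a negligible amount in total variation, and the proofs leave
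slack in every threshold applied to these quantities. On a word RAM whose words
can hold the weights, which is the model of~\cite{FJ}, the running times are
thus multiplied by a factor polylogarithmic in $n/(\eps\delta)$.

\section{Algorithms for knapsack solutions}\label{sec:algo}

\subsection{Tuning the parameter}

Let $\theta(t):=\mu(\cK)$ be the probability that a Boltzmann sample is a
solution. We say that $t$ is \emph{tuned} if $\theta(t)\ge1/4$ and, unless
$t=0$, also $\theta(t)\le3/4$. In Algorithm~\ref{algo:tune},
$\widehat\theta(t)$ is the proportion of solutions among $64A$ new calls to
$\Gamma([n])$ at parameter $t$.

\begin{algorithm}[ht]\small
\caption{\textsc{Tune}}\label{algo:tune}
\lIf{$\widehat\theta(0)\ge3/8$}{\Return $0$}
$t_-\lar0$; $t_+\lar n$\;
\While{$t_+-t_->n^{-1/2}$}{
$t\lar(t_-+t_+)/2$; $h\lar\widehat\theta(t)$\;
\lIf{$3/8\le h\le5/8$}{\Return $t$}
\leIf{$h<3/8$}{$t_-\lar t$}{$t_+\lar t$}}
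\Return $(t_-+t_+)/2$\;
\end{algorithm}

\begin{lemma}[Tuning]\label{lem:tune}
\textsc{Tune} has expected running time $O(nA^3)$, and it returns a tuned
parameter with probability at least $1-e^{-A}$. At every tuned parameter,
$\rho\ge1/(6n)$.
\end{lemma}

The proof is given in Section~\ref{sec:tune}.

\subsection{Pooled trials}

Given $t$, we divide the items into three classes. The class of \emph{dense}
items is
\[
D:=\{i:\ a_i\le1\}.
\]
If $p([n]\setminus D)\le\kappa+2$, we set $L:=[n]\setminus D$ and
$H:=\varnothing$. Otherwise, $L$ is the shortest initial segment of
$[n]\setminus D$ such that $p(L)\ge\kappa$, and $H$ consists of the remaining,
heavier, items. In both cases $p(L)\le\kappa+2$, so the items of $L$ are cheap
enough to be redrawn at every trial. The two other classes are drawn from
pools, as described in Algorithm~\ref{algo:round}.

\begin{algorithm}[ht]\small
\caption{\textsc{Round}$(t)$ [$M$ pooled trials]\label{algo:round}}
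Give each item of $D\cup H$ an independent uniform colour in $[r]$\;
\For{$c\lar1$ \KwTo $r$}{
Let $D_c$ and $H_c$ be the sets of items of colour $c$ in $D$ and in $H$\;
Fill a pool with $r$ independent calls to $\Gamma(D_c)$\;
\lIf{$H\neq\varnothing$}{fill a pool with $r|L|$ independent calls to $\Gamma(H_c)$}}
\For{$u\lar1$ \KwTo $M$}{
Choose an independent uniform position in each pool\;
Let $S_u$ be the union of the chosen entries and of a new call to $\Gamma(L)$\;}
\Return $\hr:=\frac1M\sum_{u=1}^Mf(S_u)$\;
\end{algorithm}

Each entry of a pool is stored with its size. A trial $S_u$ is stored as its
list of positions together with $S_u\cap L$. Its score is computed from the
stored sizes, so $S_u$ is never written out unless it is to be output.

\begin{lemma}\label{lem:law}
The trials $S_1,\ldots,S_M$ are exchangeable. Each of them has law $\mu$ and is
independent of the colours and of the positions. In particular $\EE\hr=\rho$.

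For $S\subseteq[n]$, a round conditioned on $S_1=S$ is obtained from an
ordinary round as follows: the entries chosen by the first trial, and its call
to $\Gamma(L)$, are overwritten with the corresponding traces of $S$.
\end{lemma}
\begin{proof}
Exchangeability is clear. Fix the colours and the positions. The entries of the
pools and the calls to $\Gamma(L)$ are then independent. Those that make up
$S_1$ are Boltzmann samples on the blocks of a partition of $[n]$, so their
union has law $\mu$. Prescribing this union prescribes each of them and leaves
the law of all the others unchanged.
\end{proof}

We call the conditioned round a \emph{round planted at $S$}.

\subsection{Counting}

\begin{theorem}[Approximate counting]\label{theo:count}
For $\eps\in(0,1)$, define $\textsc{Count}[\eps]$ as the following algorithm,
with $\delta=1/2$ in~\eqref{eq:A}. It calls \textsc{Tune} to obtain $t$,
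computes the average $\overline\rho$ of $\lceil C\eps^{-2}\rceil$ independent
calls to $\textsc{Round}(t)$, where $C$ is a large enough constant, and returns
$Ze^t\overline\rho$.

Then the output of $\textsc{Count}[\eps]$ lies in $[(1-\eps)K,(1+\eps)K]$ with
probability at least $3/4$, and the expected running time is
$O(n\eps^{-2}(\ln n)^5)$.
\end{theorem}

The exponent of $n$ cannot be lowered. An input whose weights all equal $T+1$
has one solution, and it has two if a single weight is changed to $1$. Telling
these cases apart requires reading $\Omega(n)$ weights.

\subsection{Sampling}

To draw a solution, it is natural to select a trial of a round with probability
proportional to its score. For this we need an upper bound $b$ on $\hr$, and we
call a round \emph{moderate} if $\hr\le b$. Discarding the other rounds creates
a bias. Algorithm~\ref{algo:sample} corrects it by means of planted rounds. The
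symbol $\partial$ denotes an initial state, and $C_2$ is a constant fixed in
Section~\ref{sec:sampler}.

\begin{algorithm}[ht]\small
\caption{$\textsc{Sample}[\delta]$}\label{algo:sample}
$t\lar\textsc{Tune}$\;
Let $\widetilde\rho$ be the median of $O(A)$ averages of $O(1)$ calls to $\textsc{Round}(t)$\;
\lIf{$\widetilde\rho=0$}{\Return $\varnothing$}
$b\lar4C_2\widetilde\rho$; $X\lar\partial$\;
\For{$k\lar1$ \KwTo $\lceil48C_2A\rceil$}{
\If{$X=\partial$, or a new round planted at $X$ is moderate}{
Run a new ordinary round\;
\If{it is moderate}{
Set $X\lar S_u$ with probability $f(S_u)/(Mb)$, for $u=1,\ldots,M$\;
With the remaining probability, leave $X$ unchanged\;}}}
\Return $X$, or $\varnothing$ if $X=\partial$\;
\end{algorithm}

\begin{theorem}[Almost uniform sampling]\label{theo:sample}
$\textsc{Sample}[\delta]$ always returns a solution. The law of its output is
within total variation distance $O(\delta)$ of $\pi$, and its expected running
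time is $O(n(\ln(n/\delta))^6)$.
\end{theorem}

Dividing $\delta$ by a constant brings the distance below $\delta$. Combining
the two theorems with Proposition~\ref{prop:euler} gives the following.

\begin{corollary}[Multisets]
Theorems~\ref{theo:count} and~\ref{theo:sample} hold for the class $\cM$, with
$n$ replaced by $\sum_i\big(1+\lfloor\log_2(T/w_i)\rfloor\big)$.
\end{corollary}

\section{Analysis of the complexity}\label{sec:comp}

After recalling three classical inequalities, we bound the acceptance
probability and the cost of a round. The heart of the analysis is
Proposition~\ref{prop:corr}, which states that knowing one trial seldom raises
the expected score of another by more than a constant factor. Both theorems
follow from it.

\subsection{Three inequalities}

The \emph{Efron--Stein inequality}~\cite{ES} states that a function $h$ of
independent variables satisfies $\Var h\le\sum_i\EE\Var_ih$, where $\Var_i$ is
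the variance in the $i$th variable, the others being fixed.

Next, write $v_i:=a_i^2p_i(1-p_i)$. Let $B$ be a set of items with $a_i\le A$
for all $i\in B$, and with $s^2:=v(B)>0$. Under $\mu$, the variable
$Y:=a(S\cap B)$ has variance $s^2$, and the third absolute central moments of
its terms add up to at most $As^2$. The \emph{Berry--Esseen theorem}, whose
constant is less than~$1$ (see~\cite{Sh}), gives
\begin{equation}\label{eq:BE}
\sup_y\Big|\PP(Y\le y)-\Phi\Big(\frac{y-\EE Y}{s}\Big)\Big|\le\frac As .
\end{equation}

Finally, consider a finite product probability space. For $\alpha\in[0,1]$, the
\emph{noise operator} is defined by $N_\alpha h(\xi):=\EE h(\xi')$, where each
coordinate of $\xi'$ is, independently, copied from $\xi$ with probability
$\alpha$ and redrawn otherwise. The \emph{general hypercontractivity
theorem}~\cite[Ch.~10]{OD} assumes that every outcome of every factor has
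probability at least $\lambda$. It states that, for $q>2$, $q':=q/(q-1)$ and
$0\le\tau\le(q-1)^{-1/2}\lambda^{1/2-1/q}$,
\[
\|N_\tau h\|_q\le\|h\|_2\qquad\text{and}\qquad\|N_\tau h\|_2\le\|h\|_{q'} .
\]
Take $\lambda=1/4$. Since $N_\alpha=N_{\sqrt\alpha}N_{\sqrt\alpha}$ and
$\lambda^{1-2/q}\ge\lambda$, we obtain
\begin{equation}\label{eq:hyper}
\|N_\alpha h\|_q\le\|h\|_{q'}\qquad\text{for }0\le\alpha\le\frac1{4q}.
\end{equation}

\subsection{The acceptance probability}\label{sec:tune}

The next lemma compares $\rho$ with the boundary of $\cK$. It uses the fact
that the factor $e^{-a_i}$, which the score may lose near the boundary, is
matched by the probability of selecting item $i$.

\begin{lemma}\label{lem:boundary}
Let $t>0$ and $B\subseteq[n]$. For $S$ drawn from $\mu$,
\[
\EE\Var\big(\one_\cK(S)\,\big|\,S\setminus B\big)\le|B|\,\rho .
\]
\end{lemma}
\begin{proof}
The variance $\Var_i\one_\cK$ equals $p_i(1-p_i)$ if
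$t-a_i<a(S\setminus\{i\})\le t$, and it equals $0$ otherwise. Hence
\[
\EE\Var_i\one_\cK=p_i\,\PP\big(i\notin S,\ t-a_i<a(S)\le t\big).
\]
On this last event $f(S)\ge e^{-a_i}$, so its probability is at most
$e^{a_i}\rho$. As $p_ie^{a_i}<1$, we get $\EE\Var_i\one_\cK\le\rho$. It remains
to apply the Efron--Stein inequality to the items of $B$, conditionally on
$S\setminus B$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tune}]
Let $t$ be tuned. If $t=0$ then $\rho=\theta(0)\ge1/4$. Otherwise,
Lemma~\ref{lem:boundary} with $B=[n]$ gives
\[
\rho\ge\frac{\theta(t)(1-\theta(t))}n\ge\frac3{16n}>\frac1{6n}.
\]

Algorithm~\ref{algo:tune} computes at most $2+\frac32\log_2n\le3A$ estimates,
which gives the running time by~\eqref{eq:cost}. By Hoeffding's inequality,
each estimate errs by more than $1/8$ with probability at most $2e^{-2A}$. So
with probability at least $1-6Ae^{-2A}\ge1-e^{-A}$ none of them does. Assume
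this from now on. A value returned before the last line is then tuned.

We have $\EE a(S)\le\sum_ia_ie^{-a_i}\le n/e$, so Markov's inequality gives
$\theta(n)\ge1-1/e>1/2$. Hence the loop maintains
$\theta(t_-)<1/2<\theta(t_+)$. Moreover
\[
|\theta'(t)|=\big|\Cov\big(\one_\cK(S),w(S)/T\big)\big|
\le\tfrac12\cdot\tfrac12\sqrt n,
\]
because $w_i\le T$ for all $i$. The value returned in the last line is within
$\frac12n^{-1/2}$ of a point where $\theta=1/2$, so it satisfies
$|\theta-1/2|\le1/8$.
\end{proof}

\subsection{Complexity of a round}

We put $\sigma_L^2:=v(L)$.

\begin{lemma}\label{lem:classes}
Assume that $H\ne\varnothing$. Then $p_j\le(\kappa+1)/|L|$ for all $j\in H$,
and $a_i\le A$ for all $i\in L$. Moreover $A/\sigma_L\le\sqrt{2/C_0}$.
\end{lemma}
\begin{proof}
Since $p_i\le1/2$, we have $\kappa\le p(L)\le\kappa+1$, and therefore
$p(H)>1$. The first claim holds because the $p_i$ are non-increasing. If some
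$i\in L$ had $a_i>A$, then so would all the items of $H$, and we would get
$p(H)\le ne^{-A}<1$. Finally, $a_i>1$ on $L$, so
$\sigma_L^2\ge p(L)/2\ge C_0A^2/2$.
\end{proof}

\begin{lemma}\label{lem:time}
For every $t$, an ordinary or planted round has expected running time
$O(nA^5)$.
\end{lemma}
\begin{proof}
We apply~\eqref{eq:cost}, with $\ln n\le A$. The pools of dense items cost
$O(r(r+n)A)$ in total. By Lemma~\ref{lem:classes}, the pools of heavy items
cost
\[
O\big(r|L|\,(r+p(H))\,A\big)=O\big((r^2n+rn\kappa)A\big).
\]
The trials cost $O(M(r+\kappa A))$. Planting, or writing out one trial, costs
$O(n+r)$. All these terms are $O(nA^5)$.
\end{proof}

\subsection{A finer bound when there are heavy items}

When $H\neq\varnothing$ we need to compare $\rho$ with the inverse of the
standard deviation of $a(S)$. We leave out the very heavy items, and define
\[
V:=\{i:\ a_i>A\},\qquad \sigma^2:=v([n]\setminus V).
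\]
By Lemma~\ref{lem:classes} we have $V\subseteq H$ and $\sigma\ge\sigma_L\ge A$.
Moreover $\PP(S\cap V\ne\varnothing)\le1/100$.

\begin{lemma}\label{lem:fine}
If $t$ is tuned and $H\neq\varnothing$, then $A/\sigma=O(|L|\,\rho)$.
\end{lemma}
\begin{proof}
Note that $t>0$, since $D\neq[n]$. Define the independent variables
\[
Y:=a(S\cap L),\qquad R:=a\big(S\setminus(L\cup V)\big),
\]
of variances $\sigma_L^2$ and $\sigma_R^2:=\sigma^2-\sigma_L^2$, and let
$y_0:=t-\EE Y$. As $t$ is tuned, $\PP(Y+R\le t)\ge1/4$ and
$\PP(Y+R>t)\ge1/4-1/100$. Both probabilities exceed $1/9$, so Chebyshev's
inequality gives
\[
|y_0-\EE R|=|t-\EE(Y+R)|\le3\sigma .
\]
We claim that
\begin{equation}\label{eq:window}
\PP\big(|R-y_0|\le7\sigma_L\big)\ge\varphi(6)\,\sigma_L/\sigma .
\end{equation}
If $\sigma_R\le\sigma_L$, then $|y_0-\EE R|\le5\sigma_L$. Since
$|R-\EE R|\le2\sigma_L$ with probability at least $3/4$, the claim holds. If
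$\sigma_R>\sigma_L$, then $|y_0-\EE R|\le5\sigma_R$, so the interval
$[y_0-\sigma_L,y_0+\sigma_L]$ lies within $6\sigma_R$ of $\EE R$.
By~\eqref{eq:BE}, $R$ falls in this interval with probability at least
\[
\frac{2\varphi(6)\sigma_L}{\sigma_R}-\frac{2A}{\sigma_R}
\ge\frac{\varphi(6)\sigma_L}{\sigma_R},
\]
where we used Lemma~\ref{lem:classes} and~\eqref{eq:C0}. This
proves~\eqref{eq:window}.

Now condition on $S\setminus L$, and suppose that $S\cap V=\varnothing$ and
$|R-y_0|\le7\sigma_L$. Then $S\in\cK$ if and only if $Y-\EE Y\le y_0-R$.
By~\eqref{eq:BE}, Lemma~\ref{lem:classes} and~\eqref{eq:C0}, the conditional
probability of this event lies between $\Phi(-7)/2$ and $1-\Phi(-7)/2$. The
conditional variance of $\one_\cK(S)$ is thus at least $\Phi(-7)/4$. Since $R$
is independent of $S\cap V$, Lemma~\ref{lem:boundary} with $B=L$ yields
\[
|L|\,\rho\ge\frac{99}{100}\cdot\frac{\varphi(6)\sigma_L}{\sigma}\cdot\frac{\Phi(-7)}4 .
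\]
We conclude by using $\sigma_L\ge A$.
\end{proof}

\subsection{Correlation between two trials}

For two trials of the same round, define
\[
\Psi(S):=\EE\big[f(S_2)\,\big|\,S_1=S\big].
\]
If the trials were independent, $\Psi$ would be constant and equal to $\rho$.

\begin{proposition}\label{prop:corr}
There is a constant $C_1$ such that, at every tuned parameter,
\[
\|\Psi\|_A:=\big(\EE_\mu\Psi^A\big)^{1/A}\le C_1\rho .
\]
\end{proposition}
\begin{proof}
Let $I\subseteq[r]$ be the set of colours $c$ for which the two trials choose
the same position in the pool of $D_c$. Define $J$ likewise for the pools of
the $H_c$, with $J:=\varnothing$ if $H=\varnothing$. A colour belongs to $I$
with probability $1/r$, and to $J$ with probability $1/(r|L|)$ if
$H\ne\varnothing$, all these events being independent. By Lemma~\ref{lem:law},
the pair $(I,J)$, the colouring and the set $S_1$ are mutually independent.

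Call an item \emph{shared} if it lies in $D$ and has its colour in $I$, or if
it lies in $H$ and has its colour in $J$. Given $(I,J)$, the colouring and
$S_1$, the set $S_2$ agrees with $S_1$ on the shared items, and it is a new
Boltzmann sample on the other items. Given only $(I,J)$ and $S_1$, the items
are shared independently of each other. The probability of being shared is
$|I|/r$ in $D$, it is $|J|/r$ in $H$, and it is $0$ in $L$.

Put $\Psi_{I,J}(S):=\EE[f(S_2)\mid S_1=S,I,J]$. Then $\Psi$ is the average of
the functions $\Psi_{I,J}$ over the law of $(I,J)$, and
\[
\|\Psi\|_A\le\EE\,\|\Psi_{I,J}\|_A .
\]
We split this expectation into three parts. Recall from Lemma~\ref{lem:tune}
that $\rho\ge1/(6n)\ge e^{-A}$.

\smallskip
\emph{Case 1: $|I|>A$ or $|J|>A$.} Each of these two events has probability at
most $\binom rAr^{-A}\le1/A!\le e^{-A}\le\rho$, as $A\ge6$. Since
$\Psi_{I,J}\le1$, this case contributes at most $2\rho$.

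\smallskip
\emph{Case 2: $|I|\le A$ and $J=\varnothing$.} Only dense items are shared.
Let $g:=\EE_\mu[f\mid S\cap D]$, seen as a function on the subsets of $D$. Then
\[
\Psi_{I,J}(S)=(N_\alpha g)(S\cap D),\qquad\text{with }\alpha=\frac{|I|}r\le\frac1{4A}.
\]
Dense items satisfy $1/4<1/(1+e)\le p_i\le1/2$, so~\eqref{eq:hyper} applies
with $q=A$. As $0\le g\le1$ and $\EE g=\rho$, we obtain
\[
\|\Psi_{I,J}\|_A\le\|g\|_{A/(A-1)}\le\rho^{1-1/A}\le e\rho .
\]
This case contributes at most $e\rho$.

\smallskip
\emph{Case 3: $|I|\le A$ and $1\le|J|\le A$.} Here $H\neq\varnothing$, and the
probability of this case is at most $\PP(J\ne\varnothing)\le1/|L|$. Fix $I$,
$J$ and $S_1=S$. Let $U$ be the set of items outside $V$ that are not shared.
Each item is shared with probability at most $A/r\le1/2$, so
$\EE\,v(U)\ge\sigma^2/2$. Outside $V$ we have $v_i\le A^2/4$, so
$\Var v(U)\le A^2\sigma^2/16$. Chebyshev's inequality gives
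\[
\PP\big(v(U)<\sigma^2/4\big)\le A^2/\sigma^2\le A/\sigma .
\]
Now fix a colouring with $v(U)\ge\sigma^2/4$, and condition on
$S_2\setminus U$. By~\eqref{eq:BE}, the variable $a(S_2)$ falls in any given
interval of length $1$ with probability at most
$(1+2A)/\sqrt{v(U)}\le6A/\sigma$. The score is at most $e^{-j}$ when
$t-j-1<a(S_2)\le t-j$, for $j\ge0$, and it vanishes when $a(S_2)>t$. Its
conditional expectation is therefore at most
$(6A/\sigma)\sum_{j\ge0}e^{-j}\le10A/\sigma$. Altogether, by
Lemma~\ref{lem:fine},
\[
\Psi_{I,J}(S)\le11A/\sigma=O(|L|\,\rho)\qquad\text{for every }S .
\]
The factor $|L|$ cancels against the probability of the case, which thus
contributes $O(\rho)$.
\end{proof}

\subsection{Analysis of the counting algorithm}

\begin{lemma}\label{lem:var}
At every tuned parameter, $\EE\,\hr^{\,2}\le(1+eC_1)\rho^2$.
\end{lemma}
\begin{proof}
By exchangeability and $f^2\le f$,
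\[
\EE\,\hr^{\,2}\le\frac\rho M+\EE\big[f(S_1)f(S_2)\big]=\frac\rho M+\EE_\mu[f\Psi].
\]
The first term is at most $\rho^2$, because $M=6n\ge1/\rho$. By H\"older's
inequality and Proposition~\ref{prop:corr}, the second one is at most
\[
\|f\|_{A/(A-1)}\|\Psi\|_A\le\rho^{1-1/A}\,C_1\rho\le eC_1\rho^2. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:count}]
The parameter fails to be tuned with probability at most $e^{-A}<1/8$. Suppose
that it is tuned, and take $C=8eC_1$. Since $\EE\hr=\rho$,
Lemma~\ref{lem:var} and Chebyshev's inequality give
$\PP(|\overline\rho-\rho|>\eps\rho)\le1/8$. The claim on the output follows
from~\eqref{eq:basic}. The running time follows from Lemmas~\ref{lem:tune}
and~\ref{lem:time}, with $A=O(\ln n)$.
\end{proof}

\subsection{Analysis of the sampler}\label{sec:sampler}

We set $C_2:=1+e^3C_1$.

\begin{proof}[Proof of Theorem~\ref{theo:sample}]
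The algorithm runs $O(A)$ rounds, so its expected running time is $O(nA^6)$ by
Lemmas~\ref{lem:tune} and~\ref{lem:time}. It only moves to trials of positive
score, and $\varnothing\in\cK$, so the output is a solution.

With probability at least $1-e^{-A}$ the parameter is tuned. By
Lemma~\ref{lem:var}, the average of a large enough constant number of rounds
then lies in $[\rho/2,2\rho]$ with probability at least $3/4$. So the median of
$O(A)$ such averages lies in this interval with probability at least
$1-e^{-A}$. At the price of $2e^{-A}$ in total variation, we may therefore
assume that $t$ is tuned and that
\[
2C_2\rho\le b\le8C_2\rho .
\]

\smallskip
\emph{Good solutions.} Let $\ell(S)$ be the probability that a round planted at
$S$ is moderate, and put $\ell(\partial):=1$. Call a solution $S$ \emph{bad} if
$\Psi(S)>e^3C_1\rho$, and \emph{good} otherwise. By Proposition~\ref{prop:corr}
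and Markov's inequality, the bad solutions have $\mu$-measure at most
$e^{-3A}$. By~\eqref{eq:basic} we have $\pi\le\mu/\rho\le e^A\mu$, so
\begin{equation}\label{eq:bad}
\pi(\text{bad solutions})\le e^{-2A}.
\end{equation}
If $S$ is good, then
\[
\EE[\hr\mid S_1=S]\le\frac1M+\Psi(S)\le C_2\rho\le\frac b2,
\]
and hence $\ell(S)\ge1/2$. In particular $\overline\ell:=\EE_\pi\ell\ge1/3$.

\smallskip
\emph{The Markov chain.} By exchangeability and~\eqref{eq:basic}, the
probability that an ordinary round is moderate and selects a trial equal to a
given solution $S'$ is
\[
M\cdot\mu(S')\,\ell(S')\cdot\frac{f(S')}{Mb}=\frac\rho b\,\pi(S')\ell(S')=\gamma\,\nu(S'),
\]
where
\[
\gamma:=\frac{\overline\ell\rho}b\ge\frac1{24C_2},\qquad
\nu:=\frac{\pi\ell}{\overline\ell}\le3\pi .
\]
Here $\nu$ is a probability distribution on $\cK$. The successive values
$X_0=\partial,X_1,X_2,\ldots$ of $X$ thus form a Markov chain with the
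following rule: from a state $S$, it jumps with probability $\gamma\ell(S)$ to
a new sample from $\nu$, and otherwise it stays at $S$. The distribution $\pi$
is stationary, because for every $S'\in\cK$
\[
\gamma\overline\ell\,\nu(S')+\pi(S')\big(1-\gamma\ell(S')\big)=\pi(S').
\]
At the time of its first jump, the chain has law $\nu\le3\pi$. By stationarity
of $\pi$, its law remains bounded by $3\pi$ afterwards. So by~\eqref{eq:bad},
each $X_k$ is a bad solution with probability at most $3e^{-2A}$.

\smallskip
\emph{Coupling.} Let $(X'_k)$ be a copy of the chain started from $\pi$. At
step $k$, draw a uniform variable $\omega_k\in[0,1]$ and a set $W_k$ of law
$\nu$. Let each copy jump to $W_k$ if $\omega_k\le\gamma\ell(S)$, where $S$ is
its current state. The two copies merge as soon as $\omega_k\le\gamma/2$ while
neither of them is at a bad solution. After $N:=\lceil48C_2A\rceil$ steps,
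\[
\PP(X_N\neq X'_N)\le(1-\gamma/2)^N+4Ne^{-2A}\le e^{-A}+4Ne^{-2A}=O(e^{-A}).
\]
Since $X'_N$ has law $\pi$ and $e^{-A}\le\delta$, the theorem follows.
\end{proof}

\end{document}
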